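# Optimal stopping in nearly-linear time, and Gittins indices in matrix-multiplication time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that optimal stopping of an arbitrary finite Markov chain with discount factor $\beta$ reduces to $O\big(\log^2\frac{1}{(1-\beta)\varepsilon}\big)$ policy evaluations, where $\varepsilon$ is the accuracy. The reduction is deterministic and elementary, and the count does not depend on the number of states. With known solvers for directed Laplacians, the running time is nearly linear in the number of transitions and polylogarithmic in the horizon and accuracy. We obtain the same running time for Dynkin games, for linear complementarity problems with nonsymmetric M-matrices, and for systems with arbitrary monotone Lipschitz diagonal nonlinearities. As a consequence, all Gittins indices of an $n$-state arm can be computed in $n^{\omega+o(1)}$ operations, up to logarithms of the horizon and accuracy. We prove a matching lower bound for exact computation on well-separated instances.

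## 1. Introduction

### The problem

Throughout, $Q$ is a nonnegative $n\times n$ matrix with row sums at most $\beta<1$. The main example is $Q=\beta P$ for a transition matrix $P$. Put
$$A=I-Q,\qquad H=\frac1{1-\beta},\qquad m=n+\operatorname{nnz}(Q),\qquad L=\log\frac{2H}{\varepsilon},$$
where $0<\varepsilon\le\frac12$. Operations and inequalities on vectors are coordinatewise. A scalar in place of a vector denotes a constant vector, and $\|\cdot\|$ is the maximum norm.

With running reward $R$ and terminal reward $g$, the optimal stopping problem is
$$\sup_\tau\ \mathbb E_i\Big[\sum_{t<\tau}\beta^tR(i_t)+\beta^\tau g(i_\tau)\Big].$$
Its value is $g+v^*$, where $r=R-Ag$ and
$$v^*=(r+Qv^*)^+ \tag{1}$$
(see [1, Lemma 2.1]). We work with (1) and normalize $\|r\|\le1$.

A *solve* takes a diagonal matrix $0\le D\le I$, a vector $s$ and a tolerance $\delta$, and returns $(I-DQ)^{-1}s$ to within $\delta$. This is policy evaluation for the rule that continues at state $i$ with probability $D_{ii}$.

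Niño-Mora [1] solved (1), and computed all Gittins indices, in $\frac23n^3+O(n^2)$ operations. He took the cost of one linear system as the natural benchmark. The linear systems of a Markov chain can now be solved in nearly-linear time [12, 13]. This raises two questions. Is optimal stopping as easy as a linear system? Is computing all Gittins indices?

### Previous results

**Optimal stopping on general chains.** State elimination [2] and fast pivoting [1] take $O(n^3)$ operations. Value iteration takes $O(mHL)$. Policy iteration uses $O(\min\{n,HL\})$ solves; see [4] for the first bound. Standard interior-point methods use $\tilde O(\sqrt n)$ linear systems. Their fastest general implementations, such as [6], take at least matrix-multiplication time. See [5] for the current bounds for discounted decision processes. I know of no earlier nearly-linear algorithm for (1) with polylogarithmic dependence on $H/\varepsilon$.

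**The symmetric case.** If $Q$ is symmetric, (1) is a convex quadratic program. Chen, Peng and Wang [7] solve its Laplacian form, $\ell_2$ flow diffusion, in nearly-linear time by undirected graph techniques. Vladu [8] solves it for symmetric M-matrices with $\tilde O(n^{1/3})$ linear systems. Liu, Sidford and Tu [9] give a near-optimal parallel algorithm for the related problem of scaling symmetric M-matrices. Our concern is the nonsymmetric case.

**Dynkin games.** Nested policy iteration uses $O(n^2)$ solves [4]; see [10] for a recent forward algorithm. The interior-point bounds of [11] for general discounted games are polynomial in both $n$ and $H$.

**Gittins indices.** The best bound I know is $O(n^{2.5286})$, due to Gast, Gaujal and Khun [3]. For comparison, the matrix-multiplication exponent satisfies $\omega<2.372$ [19], and a recent preprint announces $\omega\le9/4$ [20].

### New results

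Time is counted in real arithmetic operations and comparisons, as in [1, 3, 13]. The notation $\tilde O$ hides powers of $\log(nH/\varepsilon)$, and of $\log\kappa$ where $\kappa$ appears. All $\tilde O(m)$ bounds are randomized and hold with high probability.

**Theorem 1 (optimal stopping).** A deterministic algorithm uses
$$\lceil\log_2(2H/\varepsilon)\rceil\cdot\lceil\log_2(16H^2/\varepsilon)\rceil$$
solves and $O(mL^2)$ further operations, and returns $v,b\ge0$ with
$$v=(r-b+Qv)^+,\qquad b\le A^{-1}b\le\varepsilon. \tag{2}$$
Moreover $v\le v^*\le v+\varepsilon$, and the rule "continue while $v_i>0$" is $\varepsilon$-optimal from every state. The algorithm can be implemented in time $\tilde O(m)$.

**Theorem 2 (monotone nonlinearities and games).** Let $\kappa\ge1$ and $f(v)=(f_i(v_i))_i$. Suppose each $f_i$ is nondecreasing, $\kappa$-Lipschitz and evaluable at unit cost, with $|f_i(0)|\le\kappa$. Then the unique solution of
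$$Av+f(v)=0$$
can be found to within $\varepsilon$ using $O(\log^4(2\kappa H/\varepsilon))$ solves, and in time $\tilde O(m)$. In particular, the value of a Dynkin game with payoffs bounded by $1$ can be found to within $\varepsilon$ using $O(L^4)$ solves, and in time $\tilde O(m)$.

For a bandit arm, let $\Gamma$ be the smallest difference between two distinct index values, capped at $1$. Ties are allowed.

**Theorem 3 (Gittins indices).** For an $n$-state discounted arm with rewards in $[-1,1]$:

- (a) The index of any one state can be found to within $\varepsilon$ in time $\tilde O(m)$.
- (b) All indices can be found to within $\varepsilon$, deterministically, in $n^{\omega+o(1)}L^3$ operations.
- (c) All indices can be found exactly, deterministically and without knowing $\Gamma$, in $n^{\omega+o(1)}\log^3(2H/\Gamma)$ operations.

**Theorem 4 (lower bound).** Fix $\beta=\frac12$.

- (a) Every algebraic computation tree that computes all indices exactly has depth $\Omega(n^\omega)$, even under the promise $\Gamma=\Omega(n^{-2})$.
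- (b) Detecting a triangle in an $N$-vertex graph reduces, in $O(N^2)$ operations, to approximating all indices of an arm with $n=5N+2$ states to within $n^{-4}$.

So, up to logarithmic factors, optimal stopping and a single index cost as much as one policy evaluation. The full table of indices has exponent exactly $\omega$ when $H$ and $1/\Gamma$ are polynomially bounded.

**Sources of the method.** Our inner iteration is a reweighting of Kačanov type, as in iteratively reweighted least squares. Boosting a crude approximation through residual problems is standard in flow algorithms, including [7]. Lemma 8 was suggested by mass conservation in the divisible sandpile [22]. The main new step is Lemma 6. It extracts a feasible improvement from logarithmically many reweighted iterates, whether or not they have converged, and it needs no energy function or symmetry.

## 2. Preliminaries

We use repeatedly that $A^{-1}=\sum_{k\ge0}Q^k\ge I$ entrywise and that $A^{-1}\mathbf 1\le H$.

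**Lemma 5 (comparison).** Let $F:\mathbb R^n\to\mathbb R^n$ be an order-preserving contraction with fixed point $x_F$. If $x\le F(x)$, then $x\le x_F$. If $x\ge F(x)$, then $x\ge x_F$.

*Proof.* The sequence $F^k(x)$ is monotone and converges to $x_F$. ∎

The nearly-linear bounds rest on the following published result.

**Solver theorem** ([13] with the reduction in [12]; see also [14, Theorem 2]). Let $B\ge0$ have spectral radius below $1$, with $\|(I-B)^{-1}\|\le H$. Given $s$ and $0<\eta<\frac12$, one can compute, with high probability, a vector $x$ with $\|(I-B)x-s\|\le\eta\|s\|$ in time $(n+\operatorname{nnz}B)\log^{O(1)}(nH/\eta)$.

We apply it with $B=DQ$. The error in $x$ is at most $H$ times the residual. In all our solves, $\|s\|/\delta$ is polynomial in $H/\varepsilon$, and in $\kappa$ for Theorem 2. Each solve therefore takes time $\tilde O(m)$.

## 3. Proof of Theorem 1

### The algorithm

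Set
$$K=\lceil\log_2(2H/\varepsilon)\rceil,\quad T=\lceil\log_2(16H^2/\varepsilon)\rceil,\quad \delta=\frac{\varepsilon}{32H^2},\quad \theta_t=2^{-t}H+2H\delta.$$
Then $\theta_T\le\varepsilon/(8H)$. Start from $v=0$ and repeat the following *phase* $K$ times.

1. Put $b=(r-Av)^+$, $c=(Av-r)^+$ and $x^0=H\mathbf 1$.
2. For $t=1,\dots,T$, let
$$D^t=\operatorname{diag}\Big(\frac{x^{t-1}}{x^{t-1}+2c}\Big),\qquad \bar x^t=(I-D^tQ)^{-1}D^tb,$$
and compute any $x^t$ with $\bar x^t<x^t\le\bar x^t+\delta$.
3. Put $y=\max_{0\le t\le T}(x^t-\theta_t)^+$ and replace $v$ by $v+y$.

Return $v$ and $b=(r-Av)^+$.

Each iteration of step 2 is one solve: use tolerance $\delta/3$ and add $2\delta/3$. Since $\bar x^t\ge0$, we have $x^t>0$, so the divisions are well defined.

To read the algorithm, think of $b$ as the remaining gains and $c$ as the remaining costs. The vector $A^{-1}b$ is the value when all costs are waived, so it bounds the current error. We show that $y$ is feasible under the true costs and is essentially at least the optimal value under doubled costs. These two facts force $A^{-1}b$ to halve.

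### Analysis of a phase

We maintain the invariant
$$v\ge0,\qquad (r-Av)_i\ge0\ \text{ whenever }v_i>0,\qquad A^{-1}b\le H. \tag{3}$$
It holds initially because $\|r\|\le1$. Fix a phase that starts with (3).

**Lemma 6 (the increment is feasible).** If $y_i>0$, then $(b-c+Qy)_i\ge y_i$.

*Proof.* Choose $t$ with $y_i=x_i^t-\theta_t$. Since $x^0<\theta_0$, we have $t\ge1$. The choice of $t$ gives
$$x_i^{t-1}\le x_i^t+\theta_{t-1}-\theta_t=x_i^t+2^{-t}H.$$
Positivity of $y_i$ gives $2^{-t}H<x_i^t-2\delta$. Hence
$$x_i^{t-1}\le2(x_i^t-\delta)\le2\bar x_i^t.$$
From $\bar x^t=D^t(b+Q\bar x^t)$ we now get
$$(b+Q\bar x^t)_i=\bar x_i^t+2c_i\,\frac{\bar x_i^t}{x_i^{t-1}}\ge\bar x_i^t+c_i.$$
Finally, $y\ge\bar x^t-\theta_t$ in every coordinate, and $(1-\beta)\theta_t\ge\delta$. Therefore
$$(b-c+Qy)_i\ge\bar x_i^t-\beta\theta_t\ge x_i^t-\delta-\beta\theta_t\ge x_i^t-\theta_t=y_i.\qquad∎$$

Let $w$ be the value under doubled costs:
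$$w=(b-2c+Qw)^+.$$
It is used only in the analysis.

**Lemma 7 (the increment is large).** $y\ge w-\theta_T$.

*Proof.* We show by induction that $x^t\ge w$. Since $w\le b+Qw$, we have $w\le A^{-1}b\le x^0$.

Suppose $x^{t-1}\ge w$. If $w_i>0$, then
$$(b+Qw)_i=w_i+2c_i\qquad\text{and}\qquad D^t_{ii}\ge\frac{w_i}{w_i+2c_i}.$$
So $w_i\le D^t_{ii}(b+Qw)_i$. This also holds when $w_i=0$. By Lemma 5, $w\le\bar x^t\le x^t$.

Thus $y\ge x^T-\theta_T\ge w-\theta_T$. ∎

**Lemma 8 (the error bound halves).** Let $b'=(r-A(v+y))^+$. Then
$$A^{-1}b'\le\tfrac12A^{-1}b+\varepsilon/4,$$
and (3) holds after the phase.

*Proof.* We have $r-A(v+y)=b-c+Qy-y$. Where $y_i>0$, this is nonnegative by Lemma 6. Where $y_i=0$ and $v_i>0$, it is nonnegative because $c_i=0$. This proves the first two parts of (3).

Lemma 6 also gives $b'=(b-c+Qy)^+-y$. Apply the identity $(z-c)^+=z-\min(z,c)$ to this equation and to the definition of $w$:
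$$b'=b-Ay-\min(b+Qy,\,c),\qquad b-Aw=\min(b+Qw,\,2c).$$
By Lemma 7, and since $b+Qw\ge0$,
$$\min(b+Qy,\,c)\ge\min(b+Qw,\,c)-\theta_T\ge\tfrac12(b-Aw)-\theta_T.$$
Hence $b'\le\frac12b+A(\frac12w-y)+\theta_T$. Multiply by $A^{-1}\ge0$ and use $\frac12w-y\le w-y\le\theta_T$:
$$A^{-1}b'\le\tfrac12A^{-1}b+(1+H)\theta_T\le\tfrac12A^{-1}b+\varepsilon/4.$$
The right side is at most $H$, which is the third part of (3). ∎

### Conclusion

After $K$ phases, $A^{-1}b\le2^{-K}H+\varepsilon/2\le\varepsilon$. By (3), the quantity $(r-b+Qv)_i$ equals $v_i$ when $v_i>0$ and is nonpositive when $v_i=0$. This proves (2).

By (2), $v\le(r+Qv)^+$, so $v\le v^*$. The vector $u=v+A^{-1}b$ satisfies $u\ge0$ and $Au\ge r$. So $u\ge(r+Qu)^+$, and $v^*\le u\le v+\varepsilon$.

Let $S=\{i:v_i>0\}$. The value of continuing exactly on $S$ is the fixed point of $x\mapsto\mathbf 1_S\cdot(r+Qx)$. Since $v\le\mathbf 1_S\cdot(r+Qv)$, that value is at least $v\ge v^*-\varepsilon$.

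There are $KT$ solves, each accompanied by $O(m)$ other operations. ∎

### General M-matrices

**Corollary 9.** Replace the row-sum assumption by the following: $Q\ge0$ has spectral radius below $1$, and a bound $\|(I-Q)^{-1}\|\le H$ is given. Then the complementarity problem
$$x\ge0,\qquad Ax\ge r,\qquad x^{\mathsf T}(Ax-r)=0$$
can be solved to within $\varepsilon$ in time $\tilde O(m)$.

This covers every nonsingular M-matrix, after normalization. It includes undiscounted stopping of transient chains.

*Proof.* The problem is equivalent to $x=(r+Qx)^+$. Use the solver theorem to find $h$ with $\frac12\le Ah\le\frac32$. Then $\frac12\le h\le\frac32H$. The matrix $\tilde Q=\operatorname{diag}(h)^{-1}Q\operatorname{diag}(h)$ has row sums
$$1-\frac{(Ah)_i}{h_i}\le1-\frac1{3H}.$$
The vector $x/h$ solves (1) with data $\tilde Q$ and $r/h$. Apply Theorem 1 with absolute accuracy $\varepsilon/(2H)$. ∎

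## 4. Proof of Theorem 2

We use the same three steps. Each inner linear system is now replaced by a stopping problem.

The map
$$v\mapsto v-\frac{Av+f(v)}{1+\kappa}=\frac{Qv+\kappa v-f(v)}{1+\kappa}$$
is an order-preserving contraction. So the equation has a unique solution $v^\circ$. By Lemma 5, $Av+f(v)\le0$ implies $v\le v^\circ$, and likewise with both inequalities reversed.

Put $M=3\kappa^2H^2$. We maintain $v$ such that
$$b:=-Av-f(v)\ge0,\qquad A^{-1}b\le M. \tag{4}$$
This holds for $v=-\kappa H\mathbf 1$, where $0\le b\le3\kappa^2H$. Under (4), comparison and monotonicity of $f$ give
$$v\le v^\circ\le v+A^{-1}b. \tag{5}$$

### A phase

Let $\theta_t=(3/4)^tM$. Let $T$ be least with $\theta_T\le\varepsilon/(8\kappa H)$, and put $\delta=\theta_T/(6H)$. Define
$$a_i(z)=f_i(v_i+z^+)-f_i(v_i).$$
Each $a_i$ is nonnegative, nondecreasing and $\kappa$-Lipschitz, with $a_i(0)=0$.

Start from $x^0=M\mathbf 1$. At step $t=1,\dots,T$, write
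$$p=x^{t-1},\qquad k=\frac{2a(p-\theta_t)}{\theta_t},\qquad \ell^t(x)=k\cdot(x-p+\theta_t).$$
Let $\bar x^t$ be the fixed point of the order-preserving contraction
$$F^t(x)=\min\Big(p,\ \frac{b+Qx+k\cdot(p-\theta_t)}{1+k}\Big).$$
Note that
$$x\le F^t(x)\iff x\le p\ \text{ and }\ Ax+\ell^t(x)\le b. \tag{6}$$
Compute $x^t$ with $\bar x^t\le x^t\le\min(p,\bar x^t+\delta)$, as explained under "Cost" below. At the end of the phase, add $y=\max_{0\le t\le T}(x^t-\theta_t)^+$ to $v$. The new residual is
$$b'=b-Ay-a(y).$$

**The increment is feasible: $b'\ge0$.** If $y_i=0$, then $b_i'=b_i+(Qy)_i\ge0$.

Otherwise $y_i=x_i^t-\theta_t>0$ for some $t\ge1$. With $p=x^{t-1}$, the choice of $t$ gives $p_i-x_i^t\le\theta_{t-1}-\theta_t=\theta_t/3$. Hence $p_i-\bar x_i^t\le\theta_t/3+\delta\le\theta_t/2$. Since $y_i\le p_i-\theta_t$,
$$\ell_i^t(\bar x_i^t)\ge a_i(p_i-\theta_t)\ge a_i(y_i).$$
Also $y\ge\bar x^t-\theta_t$ in every coordinate. Using (6) for $\bar x^t$,
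$$(Ay)_i\le(A\bar x^t)_i+\delta-(1-\beta)\theta_t\le(A\bar x^t)_i\le b_i-\ell_i^t(\bar x_i^t)\le b_i-a_i(y_i).$$

**The increment is large.** Let $w$ solve $Aw+2a(w)=b$. By comparison, $0\le w\le A^{-1}b\le x^0$.

Suppose $w\le p=x^{t-1}$. If $w_i\le p_i-\theta_t$, then $\ell_i^t(w_i)\le0$. Otherwise $\ell_i^t(w_i)\le2a_i(p_i-\theta_t)\le2a_i(w_i)$. In either case $\ell_i^t(w_i)\le2a_i(w_i)$, so $Aw+\ell^t(w)\le b$. By (6) and Lemma 5, $w\le\bar x^t\le x^t$.

By induction, $0\le w\le x^t\le M$ for all $t$. In particular $y\ge w-\theta_T$.

**The error bound halves.** We have $a(y)\ge a(w)-\kappa\theta_T=\frac12(b-Aw)-\kappa\theta_T$. Thus $b'\le\frac12b+A(\frac12w-y)+\kappa\theta_T$, and
$$A^{-1}b'\le\tfrac12A^{-1}b+(1+\kappa H)\theta_T\le\tfrac12A^{-1}b+\varepsilon/4.$$
So (4) is preserved. By (5), the error after $\lceil\log_2(2M/\varepsilon)\rceil$ phases is at most $\varepsilon$.

**Cost.** With $D=\operatorname{diag}(1/(1+k))$, the vector $\xi=p-\bar x^t$ satisfies
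$$\xi=\big(D(Ap-b+\theta_tk)+DQ\xi\big)^+.$$
This is a stopping problem with matrix $DQ$ and rewards of norm at most $3M$. After scaling, Theorem 1 gives $\tilde\xi$ with $0\le\tilde\xi\le\xi\le\tilde\xi+\delta$. Take $x^t=p-\tilde\xi$.

A solve for $DQ$ is also a solve for $Q$. With $\Lambda=\log(2\kappa H/\varepsilon)$, there are $O(\Lambda^2)$ stopping problems, each using $O(\Lambda^2)$ solves.

### Dynkin games

In a Dynkin game, a maximizer may stop the chain for payoff $g_i$, and a minimizer may stop it for payoff $h_i\ge g_i$. Let $\Pi$ be the projection onto the box $[g,h]$. The value is the fixed point of the $\beta$-contraction $x\mapsto\Pi(r+Qx)$; see [21].

Assume $\|r\|,\|g\|,\|h\|\le1$. Take
$$\kappa=4H^2/\varepsilon,\qquad f(x)=(\kappa-1)(x-\Pi x)-r.$$
This $f$ meets the hypotheses of the theorem. Let $u$ solve $Au+f(u)=0$, and put $z=r+Qu$. Then $z=u+(\kappa-1)(u-\Pi u)$. Hence $\Pi z=\Pi u$ and
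$$u=\Pi z+(z-\Pi z)/\kappa.$$
Each $u_i$ lies between $(\Pi z)_i$ and $z_i$, so $\|u\|\le1+\beta\|u\|$. This gives $\|u\|,\|z\|\le H$, and therefore $\|u-\Pi(r+Qu)\|\le2H/\kappa$. So $u$ is within $2H^2/\kappa=\varepsilon/2$ of the value. It suffices to compute $u$ to within $\varepsilon/2$. ∎

## 5. Proof of Theorem 3

To allow recursion, let an *arm* be a triple $(Q,r,d)$ with durations $d\ge1$. For a charge $\lambda$, define $V(\lambda)$ and $C(\lambda)$ by
$$V(\lambda)=C(\lambda)^+,\qquad C(\lambda)=r-\lambda d+QV(\lambda).$$
The function $V$ is continuous and nonincreasing. So $C_i$ is continuous, decreases at rate at least $1$, and has a unique zero $\gamma_i$. For $Q=\beta P$ and $d=\mathbf 1$, this is the calibration definition of the Gittins index [15].

Lemma 5 and the definition give three facts.

- **(G1)** $V_i(\lambda)>0$ if and only if $\gamma_i>\lambda$.
- **(G2)** If $r-\eta d\le r'\le r$, the indices for $r'$ satisfy $\gamma-\eta\le\gamma'\le\gamma$.
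- **(G3)** All indices lie between $\min_i r_i/d_i$ and $\mu=\max_i r_i/d_i$. Moreover $\gamma_i=\mu$ if and only if $r_i/d_i=\mu$, because $V(\mu)=0$.

The next lemma is a block form of state elimination [2, 16].

**Lemma 10 (splitting).** Partition the states into $U$ and $W$ with $\min_U\gamma\ge\max_W\gamma$. Put $E=Q_{WU}(I-Q_{UU})^{-1}$. The *restricted arm* $(Q_{UU},r_U,d_U)$ has indices $\gamma_U$. The *eliminated arm*
$$(Q',r',d')=(Q_{WW}+EQ_{UW},\ \ r_W+Er_U,\ \ d_W+Ed_U)$$
has indices $\gamma_W$.

*Proof.* Direct calculation gives
$$(I-Q')\mathbf 1=(A\mathbf 1)_W+E(A\mathbf 1)_U, \tag{7}$$
so $Q'$ has row sums at most $\beta$.

Let $i\in U$ and $\lambda=\gamma_i$. Then $V_W(\lambda)=0$. So $V_U(\lambda)$ and $C_U(\lambda)$ satisfy the equations of the restricted arm, with $C_i(\lambda)=0$.

Let $i\in W$ and $\lambda=\gamma_i$. Then $C_U(\lambda)\ge0$, so
$$V_U=(I-Q_{UU})^{-1}(r_U-\lambda d_U+Q_{UW}V_W).$$
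Substitution gives $C_W=r'-\lambda d'+Q'V_W$. So $V_W$ and $C_W$ satisfy the equations of the eliminated arm, again with $C_i(\lambda)=0$. ∎

**Part (a).** Apply Theorem 1 to the rewards $r-\lambda$ with absolute accuracy $\varepsilon/2$. By (2), $v$ is the exact value at charge $\lambda$ for the rewards $r-b$. By (G1) and (G2), $v_i>0$ implies $\gamma_i>\lambda$, while $v_i=0$ implies $\gamma_i\le\lambda+\varepsilon/2$. Bisection on $[-1,1]$ needs $O(\log(1/\varepsilon))$ such calls.

**Part (b).** Put $J=\lceil\log_2(4/\varepsilon)\rceil$ and $\eta=\varepsilon/(2J)$. Each node of the recursion holds an arm and an interval $[\lambda_-,\lambda_+]$. The root holds the input and $[-1,1]$. Empty arms are discarded.

At depth $J$, output $\lambda_-$ for every state of the node. At smaller depth, let $\lambda$ be the midpoint and do the following.

1. Apply Theorem 1 to $r-\lambda d$ with absolute accuracy $\eta$, obtaining $v$ and $b$.
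2. Replace $r$ by $r-b$. By (2) and (G1), $U=\{i:v_i>0\}$ is now exactly the set of states with index above $\lambda$.
3. Recurse on the restricted arm with $[\lambda,\lambda_+]$ and on the eliminated arm with $[\lambda_-,\lambda]$.

*Correctness.* Step 2 lowers each index by an amount in $[0,\eta]$, and step 3 preserves it. So the current index of state $i$ always lies in $[\gamma_i-\varepsilon/2,\gamma_i]$. At the leaf of $i$, the endpoint $\lambda_-$ is $-1$ or was once below its current index. The endpoint $\lambda_+$ is $1$ or was once at least its current index. Hence
$$\lambda_-\le\gamma_i\le\lambda_++\varepsilon/2\le\lambda_-+\varepsilon.$$

*Cost.* At depth $j$ we have
$$1\le d\le H(I-Q)\mathbf 1,\qquad |r|\le(1+j\eta)d.$$
Indeed, these hold at the root, and step 2 changes $r$ by at most $\eta d$. Restriction can only increase $(I-Q)\mathbf 1$. By (7), elimination applies the same nonnegative linear map to $r$, $d$ and $(I-Q)\mathbf 1$, and it does not decrease $d$.

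It follows that $\|r-\lambda d\|\le3H$, so each node needs $O(L^2)$ solves. At a node with $k$ states, perform the solves and the elimination exactly, in $k^{\omega+o(1)}$ operations each [18]. The nodes at each depth partition the states. The total is therefore $n^{\omega+o(1)}L^3$.

**Part (c).** Run (b) and renumber the states by nonincreasing estimate. For $i>k$, let $r_i^k$ and $d_i^k$ be the data of the original arm after eliminating states $1,\dots,k$. Put
$$\nu_i^k=r_i^k/d_i^k,\qquad \nu_i=\nu_i^{i-1}.$$
Factor $A=\mathcal L\,\mathcal U$ with $\mathcal L$ unit lower triangular. No pivoting is needed, since $A$ is strictly diagonally dominant. Then $\nu=(\mathcal L^{-1}r)/(\mathcal L^{-1}d)$, so $\nu$ can be computed in $n^{\omega+o(1)}$ operations. Accept and output $\nu$ if $\nu_1\ge\dots\ge\nu_n$.

*The test accepts if $\varepsilon<\Gamma$.* In this case the numbering sorts the true indices. Lemma 10 and (G3) then give $\nu_i=\gamma_i$ for every $i$.

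*If the test accepts, then $\nu=\gamma$.* Eliminating state $k$ adds a nonnegative multiple of $(r_k^{k-1},d_k^{k-1})$ to $(r_i^{k-1},d_i^{k-1})$. So $\nu_i^k$ is a convex combination of $\nu_i^{k-1}$ and $\nu_k$, with positive weight on the former. Consequently
$$\nu_i^k\le\nu_i\le\nu_k\quad\Longrightarrow\quad\nu_i^{k-1}\le\nu_i.$$
Downward induction from $k=i-1$ gives $\nu_i^{k-1}\le\nu_i\le\nu_k$ for all $k<i$. Thus state $k$ maximizes the ratio $r/d$ at the moment it is eliminated. Induction on $k$, using (G3) and Lemma 10, gives $\nu_k=\gamma_k$.

Try $\varepsilon=(2H)^{-2^j}$ for $j=0,1,\dots$ until the test accepts. The cost bounds grow geometrically, and the last attempt has $L=O(\log(2H/\Gamma))$. ∎

## 6. Proof of Theorem 4

Given $X,Y,Z\in[0,1]^{N\times N}$, we build an arm whose indices reveal the diagonal of $XYZ$. Put $\beta=\frac12$, $\Delta=1/(2N+1)$ and $\lambda_i=2i\Delta$.

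The states are $q_i,q_i',q_i''$ for $1\le i\le N$, together with $z_0,\dots,z_{2N+1}$. The transitions are as follows.

- State $q_i$ moves to $q_j'$ with probability $X_{ij}/N$.
- State $q_j'$ moves to $q_k''$ with probability $Y_{jk}/N$.
- State $q_k''$ picks $l\in\{1,\dots,N\}$ uniformly. It moves to $z_{2l}$ with probability $1-Z_{kl}$, and to each of $z_{2l\pm1}$ with probability $Z_{kl}/2$.
- All remaining probability, including all probability out of each $z_l$, goes to $z_0$.

State $z_l$ has reward $l\Delta$. The states $q_j'$ and $q_k''$ have reward $1$. The rewards of the $q_i$ are chosen below.

For $\lambda\in[0,1]$ we have $V(z_l)=(l\Delta-\lambda)^+$. The index of $z_l$ is $l\Delta$, and the states $q_j'$ and $q_k''$ have index $1$.

Fix $i$ and let $\lambda=\lambda_i+\sigma$ with $0\le\sigma\le\Delta$. Then
$$V(q_k'')=1-\lambda+\frac1{2N}\Big[\sum_{l>i}(\lambda_l-\lambda)+\frac{Z_{ki}}2(\Delta-\sigma)\Big],$$
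$$V(q_j')=1-\lambda+\frac1{2N}\sum_kY_{jk}V(q_k'').$$
Therefore
$$C_{q_i}(\lambda)=r(q_i)-\lambda+B_i(\lambda)+\tau_i(\Delta-\sigma),\qquad \tau_i=\frac{(XYZ)_{ii}}{16N^3}\le\frac1{16},$$
where
$$B_i(\lambda)=\frac{(X\mathbf 1)_i}{2N}(1-\lambda)+\frac{(XY\mathbf 1)_i}{4N^2}\Big[1-\lambda+\frac1{2N}\sum_{l>i}(\lambda_l-\lambda)\Big].$$
Write $B_i(\lambda_i+\sigma)=B_i(\lambda_i)-\alpha_i\sigma$. Both $B_i(\lambda_i)$ and $\alpha_i$ lie in $[0,\frac78]$. All these numbers can be computed in $O(N^2)$ operations, since only matrix-vector products occur.

Choose $r(q_i)=\lambda_i-B_i(\lambda_i)\in[-1,1]$. Then
$$C_{q_i}(\lambda_i+\sigma)=-(1+\alpha_i)\sigma+\tau_i(\Delta-\sigma).$$
So the index of $q_i$ is $\lambda_i+\sigma_i$, where
$$\sigma_i=\frac{\tau_i\Delta}{1+\alpha_i+\tau_i}\in\Big[\frac{\tau_i\Delta}2,\ \frac\Delta{16}\Big],\qquad \tau_i=\frac{(1+\alpha_i)\sigma_i}{\Delta-\sigma_i}. \tag{8}$$

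**Part (b).** Let $X=Y=Z$ be the adjacency matrix of the graph. If vertex $i$ lies in no triangle, then $\sigma_i=0$. Otherwise $\tau_i\ge1/(8N^3)$, so $\sigma_i\ge1/(48N^4)>2n^{-4}$. Accuracy $n^{-4}$ distinguishes the two cases.

**Part (a).** Let all entries of $X,Y,Z$ range over $(\frac12,1)$. Then $\tau_i\ge1/(128N)$, so $\Delta/(256N)\le\sigma_i\le\Delta/16$. All other indices are multiples of $\Delta$. Hence $\Gamma=\Omega(n^{-2})$.

Suppose a tree of depth $s$, using $+,-,\times,\div$ and comparisons, computes the indices on these instances. Its finitely many paths partition the parameter cube into semialgebraic sets. So one path is followed on a set with nonempty interior.

By (8), that path yields a straight-line program of length $s+O(N^2)$ that computes $\operatorname{tr}(XYZ)$ on an open set, and hence identically as a rational function.

The Baur–Strassen theorem [17] computes all first partial derivatives of a rational function with constant-factor overhead. The derivatives of $\operatorname{tr}(XYZ)$ with respect to $Z$ are the entries of $XY$. So $N\times N$ matrices can be multiplied in $O(s+N^2)$ operations.

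Any such program, even with divisions, has length at least half the rank of the matrix-multiplication tensor, and that rank is at least $N^\omega$ [18, Chapters 7, 14 and 15]. Thus $s+N^2=\Omega(N^\omega)$.

Finally, the outputs depend on all $N^2$ entries of $Z$, and each input number involves at most two of them. So $s=\Omega(N^2)$, and therefore $s=\Omega(n^\omega)$. ∎

## 7. Scope of the results

Our bounds are not strongly polynomial. They depend logarithmically on $H$ and on $1/\varepsilon$ or $1/\Gamma$. The operation counts in [1, 3] have no such dependence and also cover undiscounted recurrent chains. Whether all indices can be computed exactly in $n^{\omega+o(1)}$ operations on every instance remains open.

Some dependence on accuracy should be expected in Theorem 1. A solve can be done by repeated squaring of $DQ$, so Theorem 1 gives polylogarithmic parallel time whenever $H/\varepsilon$ is polynomial in $n$. In contrast, deciding whether $v_i^*>0$ is P-hard, even for $\beta=\frac12$.

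To see this, represent each wire of a NAND circuit by its value $x$ and its complement $\bar x$. A gate $g$ with inputs $h,k$ is computed by
$$\bar x_g=(x_h+x_k-1)^+,\qquad u_g=(x_h+\bar x_k-1)^+,\qquad x_g=(\bar x_h+u_g)^+.$$
Number the variables topologically and multiply the $j$-th by $4^{-j}$. The result is an instance of (1) with row sums at most $\frac12$. So, unless $\mathrm P=\mathrm{NC}$, the dependence of the parallel time on accuracy cannot be removed.
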